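\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,textwidth=158mm,textheight=235mm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\renewcommand{\paragraph}[1]{\par\addvspace{.6\baselineskip}\noindent
  {\normalfont\itshape #1}\enspace\ignorespaces}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\loc}{\mathrm{loc}}
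\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\veps}{\vec\varepsilon}
\newcommand{\vu}{\vec u}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\Ex}{\mathbb E}
\title[Universality of Zakharov blow-up]{Universality of self-similar blow-up
near the critical mass for the two-dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the finite-time singularities of the two-dimensional Zakharov
system when the mass is slightly above that of the ground state. Every such
blow-up solution in the energy space converges, after rescaling, to a
Glangetas--Merle self-similar profile. In this mass range the blow-up data
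form an open set, which contains all data of negative energy. No symmetry is
assumed. For any given $\sigma<1$, the rescaled error is $O((T-t)^\sigma)$
once the excess mass is small, and exponents above one fail in general. The
Schr\"odinger component splits into the self-similar core and a remainder
that converges in $L^2$. The proof combines an adiabatic invariant with a
local virial identity, whose sign is obtained by averaging in time.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and self-similar blow-up solutions}

Langmuir collapse in a plasma is modeled by the Zakharov system \cite{Zakharov},
\begin{equation}\label{eq:Z}
 \ii\partial_t\psi+\Delta\psi=n\psi,\qquad \partial_tn=-\diver v,\qquad
 \partial_tv=-\nabla(n+|\psi|^2),\qquad x\in\R^2.
\end{equation}
The envelope $\psi$ is complex, and the density $n$ and velocity $v$ are real.
We have normalized the sound speed $c_0$ to one. The general case follows by
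considering $(c_0\psi,c_0^2n,c_0^3v)(c_0^2t,c_0x)$, which changes neither the
mass nor the sign of the energy. We work in the energy space
$H^1\times L^2\times L^2$, where the flow preserves the mass $\norm\psi_2^2$ and
\[
 H=\norm{\nabla\psi}_2^2+\int n|\psi|^2+\tfrac12\norm n_2^2+\tfrac12\norm v_2^2 .
\]
Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$
\cite{Kwong}, and put $M_0=\norm Q_2^2$. Solutions of mass at most $M_0$ are
global \cite{GM2}. This paper concerns the masses just above $M_0$.

\paragraph{Self-similar collapse and virial estimates.}
Glangetas and Merle \cite{GM1} found explicit self-similar blow-up solutions
with mass arbitrarily close to $M_0$. The simulations of \cite{LPSSW} suggest
that they describe collapse for general data. Merle \cite{MerleRate} showed
that no singularity forms at a slower rate, in the sense that
$\norm{\nabla\psi(t)}_2\ge c/(T-t)$.

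The closest earlier work is that of Ghoul, Liu and Masmoudi
\cite[Theorem~1.2]{GLM}. They prove that the small-parameter self-similar
solutions are asymptotically stable in the energy space, with error
$O((T-t)^\sigma)$ for $\sigma<1/50$. Their theorem applies in a neighborhood of
an exact solution, and it rests on computer-assisted spectral inequalities.
It leaves open whether other singularities occur in the same mass range.

For radial data with $H<0$, Merle \cite{MerleVirial} obtained blow-up in
finite or infinite time. Liu \cite{Liu} has recently excluded the second
alternative, for all masses and in dimensions two and three. Both results
need radial symmetry, and neither determines the rate or the profile.

\paragraph{The mass-critical NLS comparison.}
For the cubic Schr\"odinger equation in the plane with mass slightly above
$M_0$, Merle and Rapha\"el proved finite-time blow-up at negative energy,
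universality of the profile and quantization of the concentrated mass
\cite{MRUpper,MRProfile,MRQuant}. We obtain the corresponding statements for
\eqref{eq:Z}. The outcome is more rigid. For NLS the stable log--log regime
coexists with faster singularities \cite{Raphael}, whereas here there is only
one regime.

\paragraph{Exact self-similar solutions.}
The Glangetas--Merle profiles are radial functions $P_a>0$ and $N_a$, defined
for $0<a<a_*$, such that
\begin{equation}\label{eq:profiles}
 (-\Delta+1+N_a)P_a=0,\qquad V_a=-ayN_a,\qquad
 \nabla(N_a+P_a^2)=-aD_2V_a,
\end{equation}
where $D_2=2+y\cdot\nabla$. They tend to $(P_0,N_0)=(Q,-Q^2)$ as $a\to0$. We write
$M(a)=\norm{P_a}_2^2$. With $\lambda=a(T-t)$ and $y=x/\lambda$, the triple
\begin{equation}\label{eq:exact}
 \Bigl(\lambda^{-1}\e^{\ii/(a\lambda)}\e^{-\ii a\lambda|y|^2/4}P_a(y),\
 \lambda^{-2}N_a(y),\ \lambda^{-2}V_a(y)\Bigr)
\end{equation}
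solves \eqref{eq:Z} and blows up at time $T$.

\subsection{Spectral property and main theorems}

Let $L_-=-\Delta+1-Q^2$. Let $R_Q$ be its inverse on $Q^\perp$, extended by
$R_QQ=0$, and put
\[
 \B f=f-2QR_Q(Qf).
\]
At small scales the Schr\"odinger field follows the density, and small density
perturbations obey $f_{tt}=\Delta\B f$. The best decay exponent depends on the
following property of this wave equation.

\begin{proposition}[Absence of embedded eigenvalues]\label{prop:spec}
If $\omega>0$ and $f\in L^2(\R^2)$ satisfies $-\Delta\B f=\omega^2f$, then $f=0$.
\end{proposition}

As in \cite{GLM}, the Schr\"odinger error is measured in the norm
$\norm u_\loc^2=\norm{\nabla u}_2^2+\int\e^{-|y|}|u|^2\dd y$.

\begin{theorem}[Universality and stability of self-similar blow-up]\label{thm:main}
Let $\frac12<\sigma<1$. There is $\alpha^*>0$ such that the following holds for
every energy solution of \eqref{eq:Z} with $\norm\psi_2^2<M_0+\alpha^*$ whose
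maximal forward time $T$ is finite.

\textup{(i) Convergence to a self-similar profile.}
There are $a\in(0,a_*)$, $x_*\in\R^2$ and a real function $\gamma(t)$ such that,
with $\lambda=a(T-t)$ and $y=(x-x_*)/\lambda$,
\begin{equation}\label{eq:main-decomp}
 \psi=\frac{\e^{\ii\gamma}}{\lambda}
   \bigl(\e^{-\ii a\lambda|y|^2/4}P_a+\eps\bigr)(t,y),\quad
 n=\frac{(N_a+\eps_n)(t,y)}{\lambda^2},\quad
 v=\frac{(V_a+\eps_v)(t,y)}{\lambda^2},
\end{equation}
and
\begin{equation}\label{eq:main-rate}
 \norm\eps_\loc+\norm{\eps_n}_2+\norm{\eps_v}_2=O((T-t)^\sigma)
 \qquad(t\uparrow T).
\end{equation}

\textup{(ii) Decomposition of the mass.}
The remainder $\lambda^{-1}\e^{\ii\gamma}\eps(t,(\cdot-x_*)/\lambda)$ converges in
$L^2$ to a function $\psi_*$ as $t\uparrow T$. In particular
$|\psi(t)|^2\rightharpoonup M(a)\delta_{x_*}+|\psi_*|^2$ and
$\norm\psi_2^2=M(a)+\norm{\psi_*}_2^2$.

\textup{(iii) Stability.}
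The initial data of these solutions form an open subset of the energy space.
On this set $T$, $x_*$ and $a$ are continuous.
\end{theorem}

\begin{theorem}[Negative energy without symmetry]\label{thm:neg}
There is $\alpha^*>0$ such that every energy solution of \eqref{eq:Z} with
$\norm\psi_2^2<M_0+\alpha^*$ and $H<0$ blows up in finite time in both time
directions.
\end{theorem}

The solutions \eqref{eq:exact} with $M(a)<M_0+\alpha^*$ satisfy the hypotheses of
Theorem~\ref{thm:main}. The theorem therefore gives their asymptotic stability
at every initial scale, and raises the range of exponents from $\sigma<1/50$ to
$\sigma<1$.

\begin{remark}[Sharpness of the exponent]
If \eqref{eq:main-rate} holds with $o(T-t)$ on the right, then the gradient of
the remainder in (ii) tends to zero in $L^2$, and so $\psi_*=0$. The condition
$\psi_*\ne0$ is open by (ii) and (iii). It holds for data arbitrarily close to
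the late-time data of \eqref{eq:exact} \cite[Remark~1.3]{GLM}. Hence no
exponent $\sigma>1$ is possible in general. We do not prove the endpoint
$\sigma=1$, and our $\alpha^*$ depends on $\sigma$. Large masses and large
values of $a$ are not treated.
\end{remark}

\begin{remark}[Use of computer assistance]\label{rem:computer}
Appendix~\ref{app} derives Proposition~\ref{prop:spec} by hand from estimates
quoted from \cite{GLM}, three of which are proved there by interval
arithmetic. The proposition is needed only to reach exponents
$\sigma\ge\frac12$, and hence for part (ii). Theorem~\ref{thm:neg}, and parts
(i) and (iii) of Theorem~\ref{thm:main} with any $\sigma<\frac12$, use no
computer assistance.
\end{remark}

\subsection{Outline of the proof}
\leavevmode\par

\paragraph{The trapped mass.}
We borrow from \cite{GLM} the projection of $\psi$ onto the ground state
$\phi(n)$ of $-\Delta+n$, and the subtraction of the density response from the
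Schr\"odinger error. The quantity $m=|\pair\psi{\phi(n)}|^2$ is an adiabatic
invariant. One step of the classical adiabatic expansion \cite{Kato50}, which is
also used for the Landau--Pekar equations \cite{FG,LRSS}, shows that $m$ has a
limit at the blow-up time. This limit exceeds $M_0$, so it selects a parameter
$a>0$ before anything is known about the rate.

\paragraph{A local virial identity.}
Once $a$ is selected, conservation of $H$ expresses the size of the error
through a single linear functional $b$. It is then enough to differentiate $b$,
and this requires only tested equations. In the spirit of the local virial
identity of \cite{MRUpper}, the derivative is a quadratic form $\Q_\lambda$ in
the error, up to smaller terms.

\paragraph{Averaging in time.}
We do not show that $\Q_\lambda$ has a sign. We evaluate it only on
time-harmonic solutions of the linearized system, where it is given by an
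explicit identity. Compactness and Plancherel's theorem turn this into a lower
bound for its time integral. The argument is related to the RAGE theorem and to
frequency criteria in control theory \cite{Rantzer}. It is uniform as
$\lambda\to0$, although the Schr\"odinger and wave time scales separate in that
limit.

\paragraph{The Riccati law.}
A normalized error energy $Z$ then obeys, in an averaged sense and up to small
errors,
\[
 Z_\tau\le-2aZ(1-Z),\qquad \dd\tau=\dd t/\lambda .
\]
The value $Z=1$ corresponds to an expanding solution, which is incompatible with
blow-up. Hence $Z$ decays at almost the rate $\lambda^2$. At negative energy a
similar inequality shows that a global solution eventually stays at large
scales. A virial functional that follows the center of mass excludes this.

\section{Notation and known estimates}

\subsection{Spaces and energy solutions}

We write $(f,g)$ for the real $L^2$ pairing and $\pair fg=\int f\bar g$. Put
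$r=|y|$, $\Lambda=1+y\cdot\nabla$ and
\[
 \rho=Q^2,\qquad I_0=\norm{y\rho}_2^2,\qquad
 I(\lambda)=I_0+\tfrac12\lambda^2\norm{yQ}_2^2,\qquad m_Q=\norm{yQ}_2^2/M_0 .
\]
Then $\Lambda^*=-\Lambda$, $D_2^*=2-D_2$, $\norm\rho_2^2=2M_0$, and
\begin{equation}\label{eq:algebra}
\begin{aligned}
 L_-\Lambda Q&=QD_2\rho-2Q,& L_-\partial_jQ&=Q\partial_j\rho,\\
 L_-(r^2Q)&=-4\Lambda Q,& L_-(y_jQ)&=-2\partial_jQ .
\end{aligned}
\end{equation}
In particular $\B D_2\rho=\B\partial_j\rho=0$. We fix a smooth radial cutoff
$0\le\theta\le1$, equal to one for $r\le1$ and to zero for $r\ge2$.

Let $X$ be the space of real functions with $\norm u_\loc<\infty$. By
\cite[Lemma~A.6 and its proof]{GLM}, $C_c^\infty$ is dense in $X$ and, for $p>2$
and $R\ge2$,
\begin{equation}\label{eq:hardy}
 \int\langle y\rangle^{-p}u^2\le C_p\norm u_\loc^2,\qquad
 \int_{R<r<2R}u^2\le CR^2\log R\,\norm u_\loc^2 .
\end{equation}
The first embedding is compact by Rellich's theorem.

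The Cauchy problem is locally well posed in the energy space, with a lifespan
bounded below on bounded sets, continuous dependence and persistence of
regularity \cite{BC,GTV,Sanwal}; see also \cite[Appendix~C]{GLM}. Since
$\norm n_2+\norm v_2\le C(1+\norm{\nabla\psi}_2)$ by the conservation laws,
$T<\infty$ implies $\norm{\nabla\psi(t)}_2\to\infty$. The divergence-free part of
$v$ is constant in time. Removing it gives another solution, does not increase
$H$, and changes $\eps_v$ by $O(\lambda)$. \emph{We therefore assume from now on
that $v$ is a gradient.}

\subsection{Profiles and coercivity}

\begin{proposition}[{\cite[Theorem~4.2]{GM1}, \cite[Appendix~B]{GM2},
\cite[Appendix~A]{GLM}}]\label{prop:profiles}
If $a_*$ is small, then uniformly in $0\le a<a_*$ and for $k\le3$,
\[
 |\nabla^kP_a|\le C\e^{-r/2},\qquad |\nabla^kN_a|\le C\langle y\rangle^{-3-k}.
\]
These derivatives converge locally uniformly as $a\to0$. The function $M(a)$ is
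continuous and strictly increasing on $[0,a_*)$.
\end{proposition}

Put $L_a=-\Delta+1+N_a$, $F_a=(N_a+P_a^2)/a$ and $F_0=0$. By \eqref{eq:profiles},
$\nabla F_a=aD_2(yN_a)$, so that
\[
 |F_a|+\langle y\rangle|\nabla F_a|
 \le C\min\{a\langle y\rangle^{-1},a^{-1}\langle y\rangle^{-3}\}
 \le Ca^{1/2}\langle y\rangle^{-3/2}.
\]
Commuting $L_a$ with $\Lambda$, and integrating by parts in
$D_2N_a=\diver(yN_a)$, we get
\begin{equation}\label{eq:profile-id}
 L_a\Lambda P_a=-2P_a-P_aD_2N_a,\qquad (F_a,D_2N_a)=-a\norm{yN_a}_2^2 .
\end{equation}
The first identity gives $(D_2N_a,P_a^2)=-2M(a)$. The second then gives
$\norm{N_a}_2^2+\norm{V_a}_2^2=2M(a)$. Thus the Hamiltonian of $(P_a,N_a,V_a)$
is zero.

\begin{proposition}[{\cite[Lemma~B.3, Propositions~7.1 and~7.4]{GLM}}]
\label{prop:coercive}
There is $c>0$ such that
\begin{align*}
 ((L_--1)u,u)&\ge c\norm u_\loc^2&&\text{if }u\in X,\ (u,Q)=0,\\
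 (\B f,f)&\ge c\norm f_2^2&&\text{if }f\in L^2,\ (f,\rho)=0,\ (f,\nabla\rho)=0 .
\end{align*}
\end{proposition}

The proofs of these two propositions are analytic. We also use the classical
fact that $L_+=L_--2\rho$ has kernel
$\operatorname{span}\{\partial_1Q,\partial_2Q\}$ \cite{Kwong}.

\subsection{The error space}

Let $Y$ be the Hilbert space of
$\vu=(u_1,u_2,f,w)\in X\times X\times L^2\times L^2(\R^2;\R^2)$ such that $w$ is a
gradient and
\begin{equation}\label{eq:gauge}
 (u_2,Q)=0,\qquad (f,\rho)=0,\qquad (f,\nabla\rho)=0 .
\end{equation}
We denote its norm by $\norm\vu$. With $z=R_Q(Qf)$, set
\[
 \E(\vu)=((L_--1)(u_1+z),u_1+z)+((L_--1)u_2,u_2)+\frac{2(u_1,Q)^2}{M_0}
   +\tfrac12(\B f,f)+\tfrac12\norm w_2^2 .
\]
Since $(L_--1)Q=-Q$ and $z\perp Q$, Proposition~\ref{prop:coercive} shows that
$\E(\vu)$ is comparable to $\norm\vu^2$. We also define the linear functionals
\begin{equation}\label{eq:xi}
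 \xi[w]=\frac{(w,\nabla\rho)}{\norm\rho_2^2},\qquad
 \nu_j[w]=\frac{(w,\nabla\partial_j\rho)}{\norm{\partial_j\rho}_2^2},
\end{equation}
\[
 b_\lambda(\vu)=(y\rho,w)+2\lambda(u_2,\Lambda Q),\qquad
 p_\lambda(\vu)=-\int\rho w-2\lambda(u_2,\nabla Q).
\]

\section{Modulation equations and the trapped mass}

Let $\alpha>0$ and $a\ge0$ be small, and consider a solution with
$0<\norm\psi_2^2\le M_0+\alpha$. A time interval is called \emph{admissible} if
$H\le\alpha\norm{\nabla\psi}_2^2$ on it. The symbol $o(1)$ denotes a quantity
that tends to zero as $\alpha+a\to0$, uniformly over solutions and admissible
times. Constants $C$ are uniform in the same sense, unless we say otherwise.

\subsection{Choice of the parameters}

\begin{lemma}\label{lem:mod}
On an admissible interval there are $C^1$ functions $\lambda>0$, $\gamma$, $x_c$
with the following properties. Define $(\Psi,N,V)$ by
\[
 \psi=\lambda^{-1}\e^{\ii\gamma}\Psi(y),\qquad n=\lambda^{-2}N(y),\qquad
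 v=\lambda^{-2}V(y),\qquad y=(x-x_c)/\lambda,
\]
and write $(\Psi,N,V)=(P_a+\eps,N_a+\eps_n,V_a+\eps_v)$, $\eps=\eps_1+\ii\eps_2$.
Then $\veps=(\eps_1,\eps_2,\eps_n,\eps_v)$ belongs to $Y$, and
\[
 \norm\veps+\norm\eps_2+\lambda^2|H|=o(1).
\]
The parameters depend continuously on the state.
\end{lemma}

\begin{proof}
Write $H=E(\psi)+\frac12\norm{n+|\psi|^2}_2^2+\frac12\norm v_2^2$, where
$E(\psi)=\norm{\nabla\psi}_2^2-\frac12\norm\psi_4^4$. The sharp interpolation
inequality \cite{Weinstein} gives
$E(\psi)\ge(1-\norm\psi_2^2/M_0)\norm{\nabla\psi}_2^2$. After rescaling to
$\norm{\nabla\psi}_2=\norm{\nabla Q}_2$, the three terms of $H$ are therefore
$O(\alpha)$. A sequence with this gradient norm, with $E\to0$ and with limiting
mass at most $M_0$ converges to $Q$ in $H^1$, up to phases and translations
\cite[Lemma~1]{MRUpper}. So the state lies within $o(1)$ of $(Q,-\rho,0)$ up to
scaling, phase and translation.

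In physical variables, \eqref{eq:gauge} pairs $(\psi,n)$ with smooth test
functions. At $(Q,-\rho,0)$ its Jacobian in $(\gamma,\lambda,x_c)$ is diagonal,
with entries $\pm M_0$, $\pm\norm\rho_2^2$ and $\pm\norm{\partial_j\rho}_2^2$. The
implicit function theorem applies. The parameters are $C^1$ because
$(\psi,n)\in C^1_tH^{-1}$.
\end{proof}

From now on $\eps$ denotes this modulated error. Introduce
\[
 \frac{\dd\tau}{\dd t}=\frac1\lambda,\quad \xi=\lambda_t+a,\quad \nu=(x_c)_t,\quad
 \vartheta=\lambda^2\gamma_t-1,\quad \T=\xi D_2+\nu\cdot\nabla .
\]
Note that $\lambda_\tau/\lambda=\xi-a$. In the sense of distributions,
\begin{equation}\label{eq:error}
\begin{aligned}
 \partial_\tau\eps_n&=-\diver\eps_v-aD_2\eps_n+\T N,\\
 \partial_\tau\eps_v&=-\nabla(\eps_n+2P_a\eps_1+|\eps|^2)-aD_2\eps_v+\T V,\\
 \lambda\partial_\tau\eps&=-\ii\bigl(L_a\eps+(\eps_n+\vartheta)\Psi\bigr)
   +\lambda\bigl((\xi-a)\Lambda\Psi+\nu\cdot\nabla\Psi\bigr).
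\end{aligned}
\end{equation}
Differentiating \eqref{eq:gauge} gives
\begin{equation}\label{eq:rates}
 |\xi-\xi[\eps_v]|+|\nu-\nu[\eps_v]|=o(1)\norm\veps,\qquad
 |\vartheta|=o(1)\norm\veps\quad\text{if }\lambda\le8 .
\end{equation}
For $\vartheta$ we used $L_aQ=(N_a+\rho)Q$ and
$(\eps_n\Psi,Q)=(\eps_n(\Psi-Q),Q)$. Remainders will be measured by
\[
 \N=\norm\veps^2+\lambda^2(|H|+a).
\]
Observe that $\lambda a\norm\veps+\lambda^2a^2+\lambda^4H^2=o(1)\N$.

\subsection{The adiabatic invariant}

Let $\phi(n)$ be the positive normalized ground state of $-\Delta+n$, and put
$m=|\pair\psi{\phi(n)}|^2$. This quantity does not depend on $a$.

\begin{lemma}[Almost conservation of the trapped mass]\label{lem:adiabatic}
On an admissible interval, $m$ is $C^1$ and there is a $C^1$ function $\tilde m$
such that
\[
 |m_\tau|+\lambda^{-1}|\tilde m-m|+|\tilde m_t|\le C\norm\veps(a+\norm\veps).
\]
\end{lemma}

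\begin{proof}
Fix a time, and in this proof rescale with the parameters frozen at that time.
Then
\[
 \lambda\Psi_\tau=-\ii(-\Delta+N)\Psi,\qquad N_\tau=-\diver V,\qquad
 N_{\tau\tau}=\Delta(N+|\Psi|^2),
\]
and $N\in C^0L^2\cap C^1H^{-1}\cap C^2H^{-2}$.

\paragraph{Regularity of the ground state.}
Let $W^k=\{u:\langle y\rangle^2u\in H^k\}$. By the Sobolev product rules in two
dimensions, multiplication by an element of $L^2$ maps $W^k$ to $W^{k-2}$ for
$k=0,1,2$. An element of $H^{-1}$ maps $W^k$ to $W^{k-3}$ for $k=1,2$. An element
of $H^{-2}$ maps $W^2$ to $W^{-2}$.

For $\zeta$ on a small circle about $-1$, the resolvent
$(-\Delta-\rho-\zeta)^{-1}$ maps $W^{k-2}$ to $W^k$ for $k=0,1,2$. By a Neumann
series the same holds for $(-\Delta+N-\zeta)^{-1}$, analytically in $N\in L^2$
near $-\rho$. By the resolvent identity, this operator is $C^1$ in $\tau$ from
$W^{k-2}$ to $W^{k-1}$ for $k=1,2$, with derivative $O(\norm V_2)$. Contour
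integration transfers these properties to the ground-state projection. It also
transfers them to the inverse $S$ of $-\Delta+N-\mu$ on $\phi^\perp$, extended by
zero, where $\mu$ is the lowest eigenvalue. Hence
\[
 \phi_\tau=-S(N_\tau\phi)\in C^0W^1\cap C^1W^0,\qquad
 h:=S\phi_\tau\in C^0W^2\cap C^1W^1 .
\]
Since $\norm{|\eps|^2}_2\le C\norm\eps_2\norm{\nabla\eps}_2$, at the fixed time we
have
\begin{equation}\label{eq:h}
 \norm{\phi_\tau}_{W^0}+\norm h_{W^0}+\norm{h_\tau}_{W^0}
 \le C\bigl(\norm V_2+\norm{N+|\Psi|^2}_2\bigr)\le C(a+\norm\veps).
\end{equation}

\paragraph{The correction.}
Put $k_0=\pair\Psi\phi$, $k_1=\pair\Psi{\phi_\tau}$ and $k_2=\pair\Psi h$. Then
\[
 \partial_\tau k_0=-\ii\lambda^{-1}\mu k_0+k_1,\qquad
 \partial_\tau k_2=-\ii\lambda^{-1}(\mu k_2+k_1)+\pair\Psi{h_\tau}.
\]
Thus $m_\tau=2\Rea(\bar k_0k_1)$. Since
$k_1=\pair{\Psi-\sqrt{M(a)}\phi}{\phi_\tau}$ and $\sqrt{M(a)}\phi(N_a)=P_a$, the
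bound on $m_\tau$ follows from \eqref{eq:h} and \eqref{eq:hardy}.

Define $\tilde m=m+2\lambda\Ima(\bar k_0k_2)$. By scaling, this does not depend on
the frozen parameters. We find
\[
 \tilde m_t=\lambda^{-1}\tilde m_\tau
 =2\Ima\bigl(\bar k_1k_2+\bar k_0\pair\Psi{h_\tau}\bigr).
\]
The functions $\phi,\phi_\tau,h,h_\tau$ are real, and $\Ima\Psi=\eps_2$ at the fixed
time. So every imaginary part above contains a pairing with $\eps_2$, and
\eqref{eq:h} gives the remaining bounds.
\end{proof}

\subsection{Expansion of the energy}

Define
\[
 b^w=(F_a,\eps_n)-(yN_a,\eps_v),\qquad b=b^w+2\lambda(\eps_2,\Lambda P_a).
\]
For $\lambda\le8$ we have $b=b_\lambda(\veps)+o(1)\norm\veps$. Since the profile has
zero Hamiltonian,
\begin{equation}\label{eq:H}
 \lambda^2H=-2(\eps_1,P_a)+ab^w+E_2+\int\eps_n|\eps|^2,
\end{equation}
where
\[
 E_2=\norm{\nabla\eps}_2^2+\int N_a|\eps|^2+2(\eps_n,P_a\eps_1)
   +\tfrac12\norm{\eps_n}_2^2+\tfrac12\norm{\eps_v}_2^2 .
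\]
The cubic term is at most $C\norm\eps_2\norm\veps^2=o(1)\norm\veps^2$. In particular
\begin{equation}\label{eq:Qcomp}
 (\eps_1,Q)^2+|\pair\eps{P_a}|^2=o(1)\N .
\end{equation}

\begin{lemma}\label{lem:energy}
On an admissible interval,
\begin{equation}\label{eq:energy}
 \E(\veps)=-ab+m-M(a)+\lambda^2H+o(1)\N .
\end{equation}
\end{lemma}

\begin{proof}
Let $z=R_Q(Q\eps_n)$. The map $N\mapsto\phi(N)$ is analytic with values in $W^0$,
and its derivative in the direction $f$ is $-S(f\phi)$. Hence
$\sqrt{M(a)}\phi(N)=P_a-z+o(1)\norm{\eps_n}_2$ in $W^0$. The left side has the same
$L^2$ norm as $P_a$, so
\[
 \sqrt{M(a)}\pair\Psi{\phi(N)}
 =M(a)-\tfrac12\norm z_2^2+\pair\eps{P_a}-\pair\eps z+o(1)\norm\veps^2 .
\]
Take the squared modulus and use \eqref{eq:Qcomp}:
\[
 m-M(a)=2(\eps_1,P_a)-2(\eps_1,z)-\norm z_2^2+o(1)\N .
\]
Now add \eqref{eq:H}. Because $L_-z=Q\eps_n$, expanding the first term of $\E$
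gives $E_2-2(\eps_1,z)-\norm z_2^2=\E(\veps)+o(1)\N$. Finally
$a(b-b^w)=o(1)\N$.
\end{proof}

\section{Time-harmonic solutions of the linearized system}

\subsection{The virial form on modes}

In this section $\lambda\in[0,8]$ is a constant, and $\xi=\xi[w]$, $\nu=\nu[w]$.
The linearization of \eqref{eq:error} at $a=0$ is
\begin{equation}\label{eq:linear}
\begin{aligned}
 \partial_\tau f&=-\diver w-\T\rho,&
 \lambda\partial_\tau u_1&=L_-u_2+\lambda(\xi\Lambda Q+\nu\cdot\nabla Q),\\
 \partial_\tau w&=-\nabla(f+2Qu_1),&
 \lambda\partial_\tau u_2&=-L_-u_1-Qf,\qquad (u_1,Q)=0 .
\end{aligned}
\end{equation}
A \emph{mode} of frequency $\omega\in\R$ is an element $\vu$ of the
complexification of $Y$ such that $\e^{\ii\omega\tau}\vu$ solves \eqref{eq:linear}.
Real quadratic forms are extended as Hermitian forms. With
$A_Q=-2\Delta+y\cdot\nabla\rho$, define
\begin{align*}
 \mathcal V_\lambda(\vu)={}&(A_Qu_1,u_1)+(A_Qu_2,u_2)+\norm f_2^2
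   +2(f,(Q-y\cdot\nabla Q)u_1)\\
 &-(y\cdot w,\T\rho)+2\lambda(\Lambda u_2,\xi\Lambda Q+\nu\cdot\nabla Q),\\
 \Q_\lambda(\vu)={}&\mathcal V_\lambda(\vu)+\norm w_2^2+\xi b_\lambda(\vu)
   +\nu\cdot p_\lambda(\vu).
\end{align*}
Both $\Q_\lambda$ and $2\E$ equal
$2\norm{\nabla u_1}_2^2+2\norm{\nabla u_2}_2^2+\norm f_2^2+\norm w_2^2$ plus a
compact form. We write $\mathbb P$ for the $L^2$ projection onto gradients.

\begin{lemma}\label{lem:scalar}
Let $u$ be a complex function with $\norm u_\loc<\infty$ and $\pair uQ=0$. If
$L_-u=\Omega u$ for some $\Omega\in\R$, then $u=0$.
\end{lemma}

\begin{proof}
If $\Omega=1$, use Proposition~\ref{prop:coercive} and the density of $C_c^\infty$ in
$X$. Otherwise $(\Omega-1)u=-\Delta u-\rho u\in H^{-1}$, and so $u\in H^1$. The case
$\Omega<1$ is then excluded by Proposition~\ref{prop:coercive}. The case $\Omega>1$
is excluded by Kato's theorem, by which $-\Delta-\rho$ has no positive eigenvalue
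\cite{Kato59}.
\end{proof}

\begin{lemma}[Description of the modes]\label{lem:modes}
Let $\vu$ be a mode of frequency $\omega$.

\textup{(i)} If $\omega=0$, then $f=u_1=0$ and
\[
 w=-\xi y\rho-\mathbb P(\nu\rho),\qquad
 u_2=\lambda\bigl(\tfrac14\xi(r^2-m_Q)+\tfrac12\nu\cdot y\bigr)Q .
\]
Moreover $b_\lambda=-I(\lambda)\xi$ and
\[
 \Q_\lambda=(I_0-I(\lambda))|\xi|^2+2\norm{\mathbb P(\nu\rho)}_2^2
   +\tfrac12\lambda^2M_0|\nu|^2 .
\]

\textup{(ii)} If $\omega\ne0$, then $b_\lambda=0$ and $\Q_\lambda=\norm w_2^2$, and this
is positive unless $\vu=0$.

\textup{(iii)} If $\omega\ne0$ and $\lambda=0$, then $\Q_0=\E$. By
Proposition~\ref{prop:spec}, in fact $\vu=0$.
\end{lemma}

\begin{proof}
\paragraph{The form $\mathcal V_\lambda$ vanishes on modes.}
For a real, smooth and decaying solution of \eqref{eq:linear}, we have
\begin{align*}
 \partial_\tau(y\cdot w,f)&=\norm f_2^2-2(y\cdot\nabla(Qu_1),f)-(y\cdot w,\T\rho),\\
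 2\lambda\partial_\tau(\Lambda u_2,u_1)
 &=2(L_-u_2+\lambda\xi\Lambda Q+\lambda\nu\cdot\nabla Q,\Lambda u_2)
   +2(L_-u_1+Qf,\Lambda u_1).
\end{align*}
In the first line we used $(y\cdot w,\diver w)=0$, which holds for gradients in two
dimensions. Since $2(L_-u,\Lambda u)=(A_Qu,u)$, the right sides add up to
$\mathcal V_\lambda$.

A mode is smooth: by elliptic regularity if $\omega\ne0$, and by the formulas in (i)
if $\omega=0$. Apply the calculation to $\Rea(\e^{\ii\omega\tau}\vu)$, replacing $y$ by
$\chi=y\theta(y/R)$ and $\Lambda$ by $\chi\cdot\nabla+\frac12\diver\chi$. The errors are
tails of convergent integrals, except for the terms
$\int u_j\nabla u_j\cdot\nabla\diver\chi$. By \eqref{eq:hardy}, these are
$O(\sqrt{\log R}\,\norm{\nabla u_j}_{L^2(R<r<2R)})$. The squares of the annular norms
are summable over dyadic $R$, so this tends to zero along a sequence. Averaging over
a period gives $\mathcal V_\lambda(\vu)=0$ if $\omega\neq0$. If $\omega=0$, treat the
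real and imaginary parts of $\vu$ separately.

\paragraph{Zero frequency.}
Here $f=-2Qu_1$ and $L_+u_1=0$. Since $(1-\Delta)u_1=3\rho u_1\in L^2$, we have
$u_1\in H^2$. So $f$ is a combination of the $\partial_j\rho$, and $f=u_1=0$ by
\eqref{eq:gauge}. The formula for $w$ follows from
$\diver w=-\diver(\xi y\rho+\nu\rho)$. The formula for $u_2$ follows from
\eqref{eq:algebra} and Lemma~\ref{lem:scalar}. For real $\xi,\nu$, parity gives
\[
 \norm w_2^2=I_0\xi^2+\norm{\mathbb P(\nu\rho)}_2^2,\quad b_\lambda=-I(\lambda)\xi,\quad
 \nu\cdot p_\lambda=\norm{\mathbb P(\nu\rho)}_2^2+\tfrac12\lambda^2M_0|\nu|^2 .
\]
This proves (i).

\paragraph{Nonzero frequency.}
By \eqref{eq:linear} and \eqref{eq:algebra}, $\ii\omega b_\lambda=4(u_1,Q)=0$ and
$\ii\omega p_\lambda=0$. Hence $\Q_\lambda=\norm w_2^2$. If $w=0$, then $\xi=\nu=0$, and
\eqref{eq:linear} gives successively $f=0$, $u_1=0$ and $u_2=0$. This proves (ii).

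If $\lambda=0$, Lemma~\ref{lem:scalar} gives $u_2=0$ and $u_1=-R_Q(Qf)$. The function
$f_0=f+(\ii\omega)^{-1}\T\rho$ satisfies $\B f_0=\B f$ and
\[
 \ii\omega f_0=-\diver w,\qquad \ii\omega w=-\nabla\B f_0 .
\]
Pairing the first equation with $\B f_0$ gives $\pair{\B f}f=\norm w_2^2$. Hence
$\E=\norm w_2^2$. Also $-\Delta\B f_0=\omega^2f_0$. So Proposition~\ref{prop:spec} gives
$f_0=0$, and then $w=0$.
\end{proof}

\subsection{An inequality uniform in the frequency}

Let $\mathcal R_{\lambda,\omega}\vu$ be the list of residuals of the five equations
\eqref{eq:linear}, with $\partial_\tau$ replaced by $\ii\omega$. Choose a sequence
$(\varphi_j)$ of compactly supported smooth tests for this list which separates
distributions. We say that a family $\F_\lambda$, $0\le\lambda\le8$, of bounded
quadratic forms on $Y$ is \emph{positive on modes over} a compact set
$K\subset[0,8]$ if:
\begin{itemize}
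\item it is norm continuous in $\lambda$;
\item each $\F_\lambda$ is a coercive form plus a compact form;
\item $\F_\lambda(\vu)>0$ for every nonzero mode $\vu$ with $\lambda\in K$.
\end{itemize}

\begin{lemma}\label{lem:freq}
Let $\F_\lambda$ be positive on modes over $K$. There is an integer $k$ such that, for
all $\lambda\in[0,8]$ within distance $1/k$ of $K$, all $\omega\in\R$ and all $\vu$ in
the complexification of $Y$,
\[
 \F_\lambda(\vu)\ge\frac1k\norm\vu^2
   -k\sum_{j\le k}|\pair{\mathcal R_{\lambda,\omega}\vu}{\varphi_j}|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\lambda_k\to\lambda\in K$, $\omega_k\in\R$ and unit vectors
$\vu_k\rightharpoonup\vu$ such that $\limsup\F_\lambda(\vu_k)\le0$ and every tested
residual tends to zero. Since $\F_\lambda$ is coercive plus compact, $\vu\ne0$ and
$\F_\lambda(\vu)\le0$.

If $\omega_k$ has a bounded subsequence, then $\vu$ is a mode, which is a
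contradiction. So $|\omega_k|\to\infty$. Dividing the wave equations by $\omega_k$
gives $f=w=0$. If $\lambda_k\omega_k$ is unbounded, then $u_1=u_2=0$ in the same way.
Otherwise $\lambda=0$ and, along a subsequence, $\lambda_k\omega_k\to\Omega$. In this
case $L_-(u_1\pm\ii u_2)=\mp\Omega(u_1\pm\ii u_2)$ with $u_1,u_2\perp Q$, and
Lemma~\ref{lem:scalar} gives $u_1=u_2=0$. In both cases $\vu=0$, which is again a
contradiction.
\end{proof}

\section{The nonlinear virial estimate}

\subsection{The local virial identity}

\begin{proposition}\label{prop:virial}
On an admissible interval on which $\lambda\le8$,
\begin{equation}\label{eq:virial}
 b_\tau=\Q_\lambda(\veps)-2\lambda^2H+o(1)\N .
\end{equation}
\end{proposition}

\begin{proof}
The test functions in $b$ belong to $H^1$, and their dilation derivatives belong to
$L^2$. So $b$ is $C^1$ and can be differentiated using \eqref{eq:error}. From
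$\nabla F_a=aD_2(yN_a)$ and $D_2^*=2-D_2$ we get
\[
 b^w_\tau=-2ab^w+(D_2P_a^2,\eps_n)-(D_2N_a,2P_a\eps_1+|\eps|^2)
   +(F_a,\T\eps_n)-(yN_a,\T\eps_v).
\]
The contribution $(F_a,\T N_a)-(yN_a,\T V_a)$ of the profiles vanishes, by
\eqref{eq:profile-id} and parity. Next, \eqref{eq:profile-id} and
$2P_a\Lambda P_a=D_2P_a^2$ give
\begin{align*}
 \partial_\tau\bigl[2\lambda(\eps_2,\Lambda P_a)\bigr]
 ={}&4(\eps_1,P_a)+(D_2N_a,2P_a\eps_1)-(D_2P_a^2,\eps_n)\\
 &-2((\eps_n+\vartheta)\eps_1,\Lambda P_a)+2\lambda((\T-aD_2)\eps_2,\Lambda P_a).
\end{align*}
The only linear terms left in the sum are $4(\eps_1,P_a)-2ab^w$ and a term of size
$O(\lambda a\norm\veps)$. By \eqref{eq:H}, the former equals
$2E_2-2\lambda^2H+o(1)\N$.

In the quadratic terms, replace the profiles by their limits at $a=0$ and use
\eqref{eq:rates}. By Proposition~\ref{prop:profiles} and \eqref{eq:hardy}, this costs
$o(1)\N$. It gives
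\[
 b_\tau+2\lambda^2H=2E_2+(D_2\rho,|\eps|^2)-2(\eps_n\eps_1,\Lambda Q)
  +(y\rho,\T\eps_v)+2\lambda(\T\eps_2,\Lambda Q)+o(1)\N .
\]
The right side is $\Q_\lambda(\veps)+o(1)\N$, because integration by parts gives
\begin{align*}
 (y\rho,\T w)&=-(y\cdot w,\T\rho)+\xi(y\rho,w)-\nu\cdot\textstyle\int\rho w,\\
 (\T u,\Lambda Q)&=(\Lambda u,\xi\Lambda Q+\nu\cdot\nabla Q)+\xi(u,\Lambda Q)
   -\nu\cdot(u,\nabla Q).\qedhere
\end{align*}
\end{proof}

\subsection{Averaging in time}

\begin{proposition}\label{prop:average}
Let $\F_\lambda$ be positive on modes over $K$. There are $c,C>0$ and a neighborhood
$K'$ of $K$ in $[0,8]$ with the following property. If $[\tau_1,\tau_2]$ is admissible
and $\lambda\in K'$ on it, then
\[
 \int_{\tau_1}^{\tau_2}\F_\lambda(\veps)\dd\tau
 \ge\int_{\tau_1}^{\tau_2}\bigl(c\norm\veps^2-o(1)\N\bigr)\dd\tau-C\int_J\N\dd\tau .
\]
Here $J$ is the set of points of $[\tau_1,\tau_2]$ within distance one of an endpoint.
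\end{proposition}

\begin{proof}
Take $k$ and $K'$ from Lemma~\ref{lem:freq}, and let $\ell\ge1$ be a constant to be
chosen. Let $\zeta$ be a Lipschitz function supported in a subinterval of length at
most $2\ell$. Let $\lambda_0$ be a value of $\lambda$ on that subinterval. Since
$\lambda_\tau/\lambda=o(1)$, we have $\lambda/\lambda_0=1+o(1)$ there.

Compare \eqref{eq:error} with \eqref{eq:linear}, using \eqref{eq:rates} and
\eqref{eq:Qcomp}, and multiply the Schr\"odinger equation by $\lambda_0/\lambda$. This
shows that $\zeta\veps$ solves \eqref{eq:linear} at the scale $\lambda_0$, up to
residuals whose pairings with $\varphi_1,\dots,\varphi_k$ are at most
\[
 o(1)|\zeta|\N^{1/2}+C|\zeta'|\norm\veps .
\]
Apply Lemma~\ref{lem:freq} to the Fourier transform of $\zeta\veps$ in $\tau$, and
integrate in $\omega$. Plancherel's theorem and the continuity of $\F_\lambda$ give
\begin{equation}\label{eq:piece}
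 \int\zeta^2\F_\lambda(\veps)\ge\int\zeta^2\bigl(k^{-1}\norm\veps^2-o(1)\N\bigr)
   -C\int\zeta'^2\norm\veps^2,
\end{equation}
with $C$ independent of $\ell$.

For $i\in\mathbb Z$, let $\zeta_i=\cos\frac\pi2(\tau/\ell-i)$ where
$|\tau/\ell-i|\le1$, and $\zeta_i=0$ elsewhere. Let
$\chi=\min\{1,\tau-\tau_1,\tau_2-\tau\}_+$. Then
\[
 \sum_i(\chi\zeta_i)^2=\chi^2,\qquad
 \sum_i(\chi\zeta_i)'^2=\chi'^2+\chi^2\pi^2/(4\ell^2).
\]
Sum \eqref{eq:piece} over $\zeta=\chi\zeta_i$, with $\ell$ fixed so that
$C\pi^2/(4\ell^2)\le1/(2k)$. Both $\chi'$ and $1-\chi^2$ are supported in $J$ within
the interval, so the result follows.
\end{proof}

\section{Blow-up asymptotics and stability}

Put $\sigma_*=1$ if Proposition~\ref{prop:spec} is used, and $\sigma_*=\frac12$
otherwise. Fix $0<\sigma<\sigma_*$, and a small $\eta>0$ with $\sigma<\sigma_*-3\eta$.
We prove parts (i) and (iii) of Theorem~\ref{thm:main} in both cases. This also
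justifies Remark~\ref{rem:computer}.

\subsection{The Riccati inequality}

For $a>0$ define
\[
 Z=-\frac{b}{2aI_0},\qquad d=\lambda^2(1+|H|)+|m-M(a)| .
\]
By Lemma~\ref{lem:energy},
\begin{equation}\label{eq:ZE}
 |\E(\veps)-2I_0a^2Z|\le o(1)\E(\veps)+Cd .
\end{equation}
In particular $Z\ge-Cd/a^2$ and $\N\le C(a^2|Z|+d)$. If $\lambda\le8$ and $d\le a^2$,
then $|Z|\le C$, because $b^2\le C\E(\veps)$.

\begin{lemma}\label{lem:riccati}
There are $\ell,\lambda_*,C_\eta>0$ such that the following holds for $\alpha+a$ small
and $a>0$. Consider an admissible interval $[\tau,\tau']$ with $\tau'\le\tau+\ell$, on
which $\lambda\le\lambda_*$ and $d\le\bar d\le\eta a^2$. Then
\begin{equation}\label{eq:slow}
 |Z(\tau')-Z(\tau)|\le Ca\ell\bigl(|Z(\tau)|+\bar d/a^2\bigr).
\end{equation}
If $\tau'=\tau+\ell$, then
\begin{equation}\label{eq:riccati}
 Z(\tau')\le Z(\tau)-2a\ell\bigl[\sigma_*(1-Z(\tau))-2\eta\bigr]Z(\tau)
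   +C_\eta\bar d/a .
\end{equation}
Finally, $\lambda_t>0$ at any time of the interval at which $Z>1-6\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq:virial}, $|Z_\tau|\le C\N/a\le Ca(|Z|+\bar d/a^2)$. This gives
\eqref{eq:slow} when $a\ell\le1$.

On every mode with $\lambda=0$ we have
$\Q_0+\sigma_*b_0^2/I_0\ge2\sigma_*\E$. Indeed, for $\omega=0$,
Lemma~\ref{lem:modes} gives
\[
 \Q_0=2\norm{\mathbb P(\nu\rho)}_2^2,\qquad b_0^2/I_0=I_0|\xi|^2,\qquad
 2\E=I_0|\xi|^2+\norm{\mathbb P(\nu\rho)}_2^2 .
\]
For $\omega\ne0$, use part (iii) of the same lemma. Since $\sigma_*-\eta<1$, the family
\[
 \F_\lambda=\Q_\lambda+\sigma_*b_\lambda^2/I_0-2(\sigma_*-\eta)\E
\]
is therefore positive on modes over $K=\{0\}$. Choose $\lambda_*\le\eta$ with
$[0,\lambda_*]\subset K'$. Propositions~\ref{prop:virial} and~\ref{prop:average},
together with \eqref{eq:ZE}, give
\[
 Z(\tau+\ell)-Z(\tau)\le-2a\int_\tau^{\tau+\ell}
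   \bigl[(\sigma_*-\eta)Z-\sigma_*Z^2\bigr]
   +(C'+o(1)\ell)\,a\sup|Z|+C'\ell\bar d/a .
\]
Here $C'$ depends on $\eta$ but not on $\ell$. Choose $\ell\ge2+C'/\eta$, and then
take $\alpha+a$ small. By \eqref{eq:slow} we may replace $Z$ by $Z(\tau)$ on the right.
Since $|Z|\le Z+C\bar d/a^2$, this proves \eqref{eq:riccati}.

Suppose now that $Z>1-6\eta$. With absolute constants,
\[
 \norm{\eps_v}_2^2\le2\E(\veps)\le4I_0a^2Z+C\eta a^2,\qquad
 (y\rho,\eps_v)=-2I_0aZ+O(\eta a).
\]
Hence $\norm{\eps_v+2aZy\rho}_2^2\le4I_0a^2Z(1-Z)+C\eta a^2\le C\eta a^2$. Since
$\xi[y\rho]=-1$, \eqref{eq:rates} gives $\xi=2aZ+O(\sqrt\eta\,a)$. So
$\lambda_t=\xi-a>0$ if $\eta$ is small.
\end{proof}

If $Z(\tau)\le1-6\eta$, then \eqref{eq:riccati} and $Z\ge-Cd/a^2$ imply
\begin{equation}\label{eq:contract}
 Z(\tau+\ell)\le(1-2\eta a\ell)Z(\tau)+C_\eta\bar d/a .
\end{equation}

\subsection{Convergence to the profile}

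\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Take $\alpha=\alpha^*$. Since $\norm{\nabla\psi}_2\to\infty$, some interval $[t_0,T)$ is
admissible, and $\lambda\to0$ for any small reference parameter. Constants may now
depend on the solution.

\paragraph{Step 1. Selection of the parameter.}
Use first the decomposition with $a=0$. By Lemma~\ref{lem:adiabatic}, $\tilde m_t$ is
bounded and $\tilde m-m\to0$. So $m$ has a limit $m_*\le M_0+\alpha^*$.
Lemma~\ref{lem:energy} gives
\[
 c\norm\veps^2\le m-M_0+2\lambda^2|H| ,
\]
and hence $m_*\ge M_0$.

Suppose that $m_*=M_0$, and put $G=|\tilde m-M_0|+\lambda^2$. Since
$|\tilde m-m|\le C\lambda\norm\veps^2$, we have $\norm\veps^2\le CG$ near $T$. Therefore
\[
 |G_t|\le C\norm\veps^2+C\lambda\norm\veps\le CG\qquad\text{almost everywhere}.
\]
This is impossible, because $G>0$ and $G\to0$ in finite time. Thus $m_*>M_0$. By
Proposition~\ref{prop:profiles}, there is a unique $a>0$ with $M(a)=m_*$. It tends to
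zero with $\alpha^*$. From now on we use the decomposition with this $a$. Then $d\to0$
as $t\uparrow T$. Also $\tau\to\infty$, since $\lambda_\tau/\lambda$ is bounded.

\paragraph{Step 2. Convergence.}
If $Z>1-6\eta$ at all late times, then $\lambda$ is eventually increasing by
Lemma~\ref{lem:riccati}. This is absurd. So $Z(\tau_0)\le1-6\eta$ at some arbitrarily
late time $\tau_0$. Put $\tau_k=\tau_0+k\ell$ and $Z_k=Z(\tau_k)$. If $\tau_0$ is late
enough, \eqref{eq:contract} propagates $Z_k\le1-6\eta$ to all $k$ and gives
$\limsup Z_k\le0$. By \eqref{eq:slow} and \eqref{eq:ZE}, $\norm\veps\to0$. Hence
$\lambda_t\to-a$, so that $\lambda\sim a(T-t)$ and
$\lambda(\tau_{k+1})/\lambda(\tau_k)\to\e^{-a\ell}$.

\paragraph{Step 3. The rate.}
Suppose that $\norm\veps=O(\lambda^q)$ for some $0\le q\le\sigma$. Integrating
Lemma~\ref{lem:adiabatic} up to $T$ gives $|m-M(a)|=O(\lambda^{1+q})$, and so
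$d=O(\lambda^{1+q})$. Since $Z_k\to0$, \eqref{eq:riccati} gives, for large $k$,
\[
 |Z_{k+1}|\le\e^{-2a\ell(\sigma_*-3\eta)}|Z_k|+C\lambda(\tau_k)^{1+q}.
\]
Let $q'=\min\{(1+q)/2,\sigma\}$. Since $q'<\sigma_*-3\eta$, the sequence
$|Z_k|\lambda(\tau_k)^{-2q'}$ is bounded. Thus $\norm\veps=O(\lambda^{q'})$. Starting
from $q=0$, we reach $q=\sigma$ after finitely many steps.

By \eqref{eq:rates}, $x_c$ has a limit $x_*$, and
\[
 |\lambda-a(T-t)|+|x_c-x_*|=O((T-t)^{1+\sigma}).
\]
Replacing $(\lambda,x_c)$ by $(a(T-t),x_*)$ therefore changes the rescaled profiles by
$O((T-t)^\sigma)$ in $H^1\times L^2\times L^2$. The quadratic phase in
\eqref{eq:main-decomp} changes $P_a$ by $O(T-t)$ in $H^1$. This proves
\eqref{eq:main-rate}.
\end{proof}

\subsection{The limit of the remainder}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Write $s=T-t$, and let $\psi_r$ be the remainder in (ii). It is bounded in $L^2$, and
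$\norm{\nabla\psi_r}_2=O(s^{\sigma-1})$. Hence $\norm{\psi_r}_4=O(s^{(\sigma-1)/2})$,
and by H\"older's inequality
\begin{equation}\label{eq:inner}
 \norm{\psi_r}_{L^2(|x-x_*|\le2\sqrt s)}=O(s^{(2\sigma-1)/4}).
\end{equation}
Let $\chi=1-\theta((x-x_*)/\sqrt s)$. On the support of $\chi$, the core $\psi-\psi_r$
is exponentially small and $\lambda^{-2}N_a(y)$ is bounded in $L^2$. In the equation
\[
 (\ii\partial_t+\Delta)(\chi\psi)=\chi n\psi+2\nabla\chi\cdot\nabla\psi
   +(\ii\chi_t+\Delta\chi)\psi,
\]
the first term on the right is therefore $O(s^{3(\sigma-1)/2})$ in $L^{4/3}$. The other
two are $O(s^{\sigma-3/2})$ and $O(s^{-1+(2\sigma-1)/4})$ in $L^2$. Since
$\sigma>\frac12$, the right side belongs to $L^{4/3}_{t,x}+L^1_tL^2_x$ up to time $T$.
By the Strichartz estimates, $\chi\psi$ has a limit $\psi_*$ in $L^2$. By
\eqref{eq:inner}, $\chi\psi-\psi_r\to0$ in $L^2$. The remaining assertions follow,
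because the core has mass $M(a)$ and concentrates at $x_*$.
\end{proof}

\subsection{Openness of the blow-up set}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Fix a solution as in the theorem, with its parameter $a$, and let $\delta>0$ be small.
Constants may depend on this solution but not on $\delta$. Choose $t_0<T$ such that
\[
 \lambda(t_0)+\norm{\veps(t_0)}+|m(t_0)-M(a)|<\delta^3 .
\]
By continuous dependence, every nearby solution exists at time $t_0$ and satisfies
the same bound, in the decomposition with the same $a$.

For such a solution, consider the maximal admissible interval starting at $t_0$ on
which $\norm\veps\le\delta$. On it $\lambda_t\le-a/2$. So $\lambda\le\delta^3$, the
admissibility inequality is strict, and the interval has length at most
$2\delta^3/a$. Lemma~\ref{lem:adiabatic} gives $d\le C\delta^3$. Since
$|Z(t_0)|\le C\delta^3$, \eqref{eq:contract} and \eqref{eq:slow} give
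$|Z|\le C\delta^3$ throughout. By \eqref{eq:ZE},
$\norm\veps^2\le C\delta^3<\delta^2/4$.

The interval thus extends to the maximal existence time, which is at most
$t_0+2\delta^3/a$. So the nearby solution blows up. Its blow-up time, blow-up point and
limiting trapped mass are within $C\delta^3$ of $t_0$, $x_c(t_0)$ and $M(a)$. The same
holds for the fixed solution, and $M$ is continuous and strictly increasing. This
proves the continuity of $(T,x_*,a)$.
\end{proof}

\section{Blow-up at negative energy}

By time reversal, it suffices to prove Theorem~\ref{thm:neg} for positive times.
Suppose that $H<0$ and that the solution exists for all $t\ge0$. Then $[0,\infty)$ is
admissible. We use the decomposition with $a=0$, for which $b=b_\lambda(\veps)$. The
scale is bounded above, because $\lambda^2|H|=o(1)$. Put $\delta=m-M_0$. By
Lemmas~\ref{lem:energy} and~\ref{lem:adiabatic},
\begin{equation}\label{eq:delta}
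 \delta\asymp\N=\norm\veps^2+\lambda^2|H|,\qquad |\delta_\tau|\le C\delta .
\end{equation}

\subsection{Monotonicity at bounded scales}

\begin{lemma}\label{lem:large}
For all sufficiently large $t$, $\lambda(t)\ge2$.
\end{lemma}

\begin{proof}
Steps 1--3 take place on an interval that starts at some time $\tau_0$ and on which
$\lambda\le8$.

\paragraph{Step 1. A corrected virial.}
Write $I=I(\lambda)$ and $\kappa=(I-I_0/2)/I^2$. By Lemma~\ref{lem:modes}, the family
$\Q_\lambda+\kappa b_\lambda^2$ is positive on modes over $[0,8]$. Indeed, at zero
frequency it is at least $\frac12I_0|\xi|^2+2\norm{\mathbb P(\nu\rho)}_2^2$.
Propositions~\ref{prop:virial} and~\ref{prop:average}, with \eqref{eq:delta}, give
$c,C>0$ such that the function
\[
 \Xi(\tau)=b(\tau)-\int_{\tau_0}^\tau(c\delta-\kappa b^2)
\]
satisfies $\Xi(\tau_2)+C\delta(\tau_2)\ge\Xi(\tau_1)-C\delta(\tau_1)$ for
$\tau_1\le\tau_2$. Let $\Xi^*(\tau)=\max_{[\tau_0,\tau]}(\Xi-C\delta)$. This function is
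nondecreasing and locally Lipschitz, and $|\Xi^*-\Xi|\le C\delta$. So
$\tilde b=b+\Xi^*-\Xi$ satisfies
\begin{equation}\label{eq:btilde}
 |\tilde b-b|\le C\delta,\qquad \tilde b_\tau\ge c\delta-\kappa b^2
 \quad\text{almost everywhere}.
\end{equation}

\paragraph{Step 2. A corrected scale.}
Let $\Phi(r)=\int_r^\infty s\rho(s)\dd s$, so that $\nabla\Phi=-y\rho$, and put
\[
 \mathcal L=(\eps_n,\Phi)+\tfrac12\lambda^2(\eps_1,r^2Q),\qquad
 \tilde\lambda=\lambda\e^{\mathcal L/I}.
\]
From \eqref{eq:error}, \eqref{eq:algebra} and parity,
$\mathcal L_\tau=-b-I\xi+O(\norm\veps^2)$. Hence
\begin{equation}\label{eq:ltilde}
 \tilde\lambda=\lambda(1+O(\sqrt\delta)),\qquad
 \partial_\tau\log\tilde\lambda=-\tilde b/I+O(\delta).
\end{equation}

\paragraph{Step 3. Two monotonicity formulas.}
The function $g(\lambda)=\lambda^{-1/2}I(\lambda)^{-1/4}$ satisfies
$\lambda g'/g=-\kappa I$. By \eqref{eq:btilde} and \eqref{eq:ltilde},
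\begin{equation}\label{eq:mono}
 \partial_\tau\bigl(\tilde b\,g(\tilde\lambda)\bigr)
 =g(\tilde\lambda)\bigl(\tilde b_\tau+\kappa b^2+O(\delta^{3/2})\bigr)
 \ge\tfrac12c\,g(\tilde\lambda)\delta .
\end{equation}
Also $\delta\le C(\tilde b_\tau+\tilde b^2)$. So the last error in \eqref{eq:ltilde} is
at most $C_1(\tilde b_\tau+\tilde b^2)$ for some constant $C_1$. The scales
$\lambda_\pm=\tilde\lambda\e^{\pm C_1\tilde b}=(1+o(1))\lambda$ therefore satisfy
\begin{equation}\label{eq:lpm}
 \partial_\tau\log\lambda_-\le-\frac{\tilde b}{2I}\quad\text{where }\tilde b>0,\qquad
 \partial_\tau\log\lambda_+\ge0\quad\text{where }\tilde b\le0 .
\end{equation}

\paragraph{Step 4. Conclusion.}
Suppose that $\tilde b>0$ at a time when $\lambda\le4$. As long as $\lambda\le8$,
\eqref{eq:mono} gives $\tilde b\ge c_1\lambda^{1/2}$ with $c_1>0$, and $\lambda_-$
decreases. So $\lambda\le5$ at all later times, and
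$\partial_t\lambda_-\le-c_2\lambda_-^{1/2}$ with $c_2>0$. Then $\lambda_-$ vanishes in
finite time, which contradicts global existence.

Hence $\tilde b\le0$, and $\lambda_+$ is nondecreasing, on every interval on which
$\lambda\le4$. Such an interval is bounded. Otherwise $\lambda$ would be bounded below on
it, and so would $\delta$ by \eqref{eq:delta}. Then \eqref{eq:mono} would eventually make
$\tilde b$ positive. So $\lambda$ exceeds $4$ at some time. It cannot later descend from
$4$ to $2$, because $\lambda_+=(1+o(1))\lambda$ is nondecreasing in that range.
\end{proof}

\subsection{A virial functional following the center of mass}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
By Lemma~\ref{lem:large}, for large $t$ the solution is bounded in the energy space and
\[
 \norm n_2^2=\lambda^{-2}(2M_0+o(1))\le M_0,\qquad |\nu|\le C .
\]
Constants may now depend on the solution, but not on the radius $R$ below.

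Let $e$ be the density of $H$. Put $j^s=\Ima(\bar\psi\nabla\psi)$, $j^w=nv$ and
$j=j^s+j^w$. Since $v$ is a gradient, the local conservation laws are
$\partial_t|\psi|^2+2\diver j^s=0$ and $\partial_tj_k+\sum_l\partial_lT_{kl}=0$, where
\[
 T_{kl}=2\Rea(\partial_k\psi\,\partial_l\bar\psi)+v_kv_l
  +\delta_{kl}\bigl(n|\psi|^2+\tfrac12n^2-\tfrac12|v|^2-\tfrac12\Delta|\psi|^2\bigr);
\]
compare \cite{MerleVirial}. They hold for energy solutions in the sense of
distributions, by smooth approximation. The trace of $T_{kl}$ is
$2e-|v|^2-\Delta|\psi|^2$.

With $\theta_R=\theta((x-x_c)/R)$, define
\begin{gather*}
 M_R=\int\theta_R|\psi|^2,\qquad X_R=\int\theta_R(x-x_c)|\psi|^2,\qquad
 G_R=\int\theta_R(x-x_c)\cdot j,\\
 J_R^s=\int\theta_Rj^s,\qquad J_R^w=\int\theta_Rj^w,\qquad J_R=J_R^s+J_R^w,\\
 \mathfrak a_R=\int_{R\le|x-x_c|\le2R}
   \bigl(|\nabla\psi|^2+|\psi|^2+|\psi|^4+n^2+|v|^2\bigr).
\end{gather*}
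Since $\lambda$ is bounded above, there is $R_0\ge1$ such that the mass of $\psi$ in
$|x-x_c|\ge R_0$ is at most $M_0/4$. For $R\ge R_0$ we then have $M_R\ge M_0/2$ and
$|X_R|\le CR$. The conservation laws give
\begin{gather*}
 G_R'=\int\theta_R(2e-|v|^2)-\nu\cdot J_R+O(\mathfrak a_R),\qquad
 X_R'=2J_R^s-M_R\nu+O(\mathfrak a_R),\\
 |M_R'|+|J_R'|\le C\mathfrak a_R/R .
\end{gather*}
The velocity $\nu$ drops out of the derivative of
$\mathcal G_R=G_R-X_R\cdot J_R/M_R$:
\[
 \mathcal G_R'=\int\theta_R(2e-|v|^2)-\frac2{M_R}J_R^s\cdot(J_R^s+J_R^w)
   +O(\mathfrak a_R).
\]
The second term on the right is at most
\[
 \frac{|J_R^w|^2}{2M_R}\le\frac{\norm n_2^2}{2M_R}\int\theta_R|v|^2
 \le\int\theta_R|v|^2 .
\]
Next, $e\ge|\nabla\psi|^2-\frac12|\psi|^4$, and $(1-\theta_R)\psi$ has mass below $M_0$.
The sharp interpolation inequality therefore gives
$\int(1-\theta_R)e\ge-C\mathfrak a_R$. We conclude that
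\[
 \mathcal G_R'\le2H+C\mathfrak a_R .
\]
Sum this over $R=2^iR_0$, $1\le i\le k$. The annuli do not overlap, so the derivative of
$\sum_i\mathcal G_{2^iR_0}$ is at most $2kH+C$, with $C$ independent of $k$. This is
negative for large $k$. But the sum is a bounded function of time, which is a
contradiction.
\end{proof}

\appendix
\section{Absence of embedded eigenvalues}\label{app}

\subsection{Quoted estimates}

For real $f\in L^2$ and $z=R_Q(Qf)$, put
\[
 \mathcal D(f)=\norm f_2^2+(A_Qz,z)-2(f,(Q-y\cdot\nabla Q)z).
\]
We use the following results of \cite{GLM}. The first three are computer-assisted.
\begin{enumerate}
\item[(a)] $\mathcal D(f)\ge\frac1{20}\norm f_2^2$ for radial $f$ (Proposition~B.2).
\item[(b)] $\mathcal D(f)\ge(1-\sqrt{0.65252})\norm f_2^2\ge0.192\norm f_2^2$ if $f$ has
angular order one and $(f,\nabla\rho)=0$ (Proposition~B.1 and Appendix~B.6).
\item[(c)] $2.2062<Q(0)<2.20621$ (Appendix~B.2).
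\item[(d)] $\mathcal D(f)\ge\frac1{25}\norm f_2^2$ in angular orders at least two
(Proposition~B.6).
\item[(e)] $I_0<\frac{14}{15}M_0$, and $B=-rQ'/Q$ satisfies $rB'<2B$ (proof of
Lemma~B.4).
\item[(f)] The following relations hold (Appendix~B.9):
\begin{gather*}
 \norm{\nabla\partial_1\rho}_2^2
  =2\int\bigl(|\nabla Q|^2-\rho+3\rho^2\bigr)|\nabla Q|^2,\\
 5\int\rho^2|\nabla Q|^2\le13\int\rho|\nabla Q|^2-2M_0 .
\end{gather*}
\end{enumerate}

In angular orders zero and one these bounds do not directly exclude eigenvalues. The
obstruction is a rank-two form in the velocity, of the kind that appears in
\cite[Section~7]{GLM}. We estimate it using one more orthogonality relation and finer
bounds on the moments of $Q$.

\subsection{Moments of the ground state}

In this appendix $x=r^2$, and a dot denotes $x\partial_x$. Put
\[
 A=B/x,\qquad p=\dot B/B,\qquad U=1+A-AB .
\]
By (e), $p<1$. So $A$ decreases from $A_0=(Q(0)^2-1)/2$, and $1.933<A_0<1.934$ by (c).
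The equation for $Q$ reads $2\dot B=B^2-x+x\rho$, and $\dot\rho=-B\rho$. Differentiating
it, we get
\begin{equation}\label{eq:ode}
 \dot B-\ddot B=\tfrac12BxU,\qquad \dot p=p(1-p)-\tfrac12xU,\qquad
 xU=x\rho+B(1-2p).
\end{equation}
Let $\Ex$ be the expectation for the probability measure $I_0^{-1}|y\rho|^2\dd y$, and
put $\mu=\Ex A$. This measure is proportional to $x^2\rho^2\dd(\log x)$. Hence, for smooth
$\varphi$ bounded at zero and of polynomial growth,
\begin{equation}\label{eq:ibp}
 \Ex\dot\varphi=2\Ex[(B-1)\varphi].
\end{equation}

\begin{lemma}\label{lem:moments}
We have $\Ex B=1$, $\mu=M_0/I_0>\frac{15}{14}$ and $m_Q<\frac43$. Moreover
\[
 \Ex[AB]\le\mu,\qquad \Ex[A^2B]=\Ex A^2-\tfrac13\mu,\qquad
 \Var(A+\tfrac12B)\le\tfrac18 .
\]
\end{lemma}

\begin{proof}
\paragraph{Identities.}
Take $\varphi=1$ and $\varphi=A$ in \eqref{eq:ibp}. This gives $\Ex B=1$ and
$\Ex[AB]\le\mu$. Next, $I_0\mu=\int B\rho^2=\frac12\int\rho^2=M_0$. Testing the equation
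for $Q$ against $r^2Q$ and $r^3Q'$ gives
\[
 \int r^2|\nabla Q|^2=2M_0-\int r^2\rho+I_0=2\int r^2\rho-I_0 .
\]
Thus $m_Q=\frac23(1+1/\mu)<\frac43$.

Let $K=\Ex[(1-p)A^2]$. The choice $\varphi=A^2$ gives $K=\Ex[A^2(1-B)]$. The choice
$\varphi=(B-\dot B)/x^2$, with \eqref{eq:ode}, gives $2K=\frac12\Ex[AU]=\frac12(\mu+K)$.
So $K=\mu/3$.

\paragraph{The slope for $x\le1.47$.}
While $p>0$, let $s=-\dd A/\dd B=(1-p)/(px)>0$. By \eqref{eq:ode},
$\dot s=-2s+U/(2p^2)$, and $s(0)=(1+A_0)/4<\frac34$. Suppose that $s$ first reaches
$\frac34$ at a point $x\le1.47$. Then $A\ge A_0-\frac34B$ there. So
$A(1+\frac34x)=A_0+k$ with $0\le k\le\frac34A_0x$. Since $p^{-1}=1+\frac34x$ at that
point,
\begin{align*}
 U/p^2&\le(1+\tfrac34x)^2+A_0(1+\tfrac34x)-A_0^2x+k(1+\tfrac34x-2A_0x)\\
 &\le2.934-0.786x+0.5625x^2+1.451x(1-3.1x)_+ .
\end{align*}
The last expression is below $2.97$ on $[0,1/3.1]$. It is convex on $[1/3.1,1.47]$, and
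below $2.995$ at $x=1.47$. Hence $\dot s<0$, which is a contradiction. So $s<\frac34$ on
$[0,1.47]$. At $x=1.47$ this gives $p>\frac13$ and
$B\ge A_0x/(1+\frac34x)>\frac43$.

\paragraph{The slope for $x\ge1.47$.}
By \eqref{eq:ode}, $\dot p<p(1-p)-\frac12B(1-2p)$. The right side is negative if
$0\le p\le\frac13$ and $B>\frac43$, and also if $p\le0$. Recall that $B$ increases while
$p>0$. So if $p$ reached $\frac13$, it would stay below $\frac13$ afterwards. This would
give $B=O(x^{1/3})$, whereas $B\sim\sqrt x$. Hence $p>\frac13$ everywhere.

It follows that $(s-\frac12)^2p\le\frac14$. This is clear if $s\le1$. If $s>1$, then
$x>1.47$ and
\[
 (s-\tfrac12)\sqrt p\le\Bigl(\frac{1-p}{1.47p}-\frac12\Bigr)\sqrt p .
\]
The right side decreases in $p$, and it is below $0.497$ at $p=\frac13$.

\paragraph{The variance.}
In the variable $\log x$ our measure has density proportional to $\e^{-W}$, where
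$\ddot W=2\dot B>0$. The Brascamp--Lieb inequality \cite{BL} states that
$\Var\varphi\le\Ex[\dot\varphi^2/\ddot W]$. For $\varphi=A+\frac12B$ we have
$\dot\varphi=(\frac12-s)\dot B$, and so
\[
 \Var(A+\tfrac12B)\le\tfrac12\Ex[(s-\tfrac12)^2pB]\le\tfrac18\Ex B=\tfrac18 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spec}}

Suppose that $-\Delta\B f_0=\omega^2f_0$ with $0\ne f_0\in L^2$. Since $\B$ is real and
commutes with rotations and reflections, we may assume that $f_0$ is real and has the
form $f_0(r)\cos k\varphi$ in polar coordinates. Put $g=\B f_0\in H^2$ and
$w=\nabla g/\omega$. Then $\norm w_2^2=(\B f_0,f_0)$ and $w\ne0$. Since $g$ is orthogonal
to the kernel of $\B$,
\begin{equation}\label{eq:orth}
 (w,y\rho)=0,\qquad \int\rho w=0 .
\end{equation}

\paragraph{The virial identity.}
For $f\in L^2$ and $z=R_Q(Qf)$, let
$\mathfrak d(f)=\norm f_2^2+2(y\cdot\nabla(Qz),f)$. We have
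$(A_Qz,z)=2(L_-z,\Lambda z)$ and $L_-z=Qf-(f,\rho)Q/M_0$. Also
$R_Q\Lambda Q=\frac14(m_Q-r^2)Q$ by \eqref{eq:algebra}. These formulas give
\begin{equation}\label{eq:Dd}
 \mathcal D(f)=\mathfrak d(f)+\frac1{2M_0}(f,\rho)\,(f,(m_Q-r^2)\rho).
\end{equation}
Let $f=f_0-te$, where $t\in\R$ and $e$ is $D_2\rho$ or $\partial_1\rho$. Then $\B f=g$, and
$\norm w_2^2=(\B f,f)\le\norm f_2^2$ because $R_Q\ge0$. With $\chi=y\theta(y/R)$ and
$R\to\infty$,
\[
 -(\chi\cdot\nabla g,f)\to\mathfrak d(f),\qquad
 -(\chi\cdot\nabla g,f_0)=\omega^{-2}(\chi\cdot\nabla g,\Delta g)\to0 .
\]
Hence $\mathfrak d(f)=t(\nabla g,ye)$. For $k\ge2$, take $t=0$. Then
$\mathcal D(f_0)=0$, which contradicts (d). For $k=0,1$, we choose $t$ so that
$(f,G)=0$ for a suitable function $G$. Since $(f_0,G)=(w,\nabla G)/\omega$, this gives
\begin{equation}\label{eq:rank2}
 \mathfrak d(f)=\frac{(w,\nabla G)(w,ye)}{(e,G)} .
\end{equation}

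\paragraph{The radial case.}
Take $e=D_2\rho=2(1-B)\rho$ and $G=(1-\frac34r^2)\rho$. Since $(e,r^2\rho)=0$, we have
$(e,G)=\norm\rho_2^2=2\mu I_0$. When $(f,G)=0$, the product of the two pairings in
\eqref{eq:Dd} is $\frac34(\frac34m_Q-1)(f,r^2\rho)^2\le0$. So (a) gives
$\mathfrak d(f)\ge\frac1{20}\norm f_2^2$.

On the other hand, $\nabla G=-2(A-\frac34B+\frac34)y\rho$. Use \eqref{eq:orth},
\eqref{eq:rank2} and the inequality $st\le\frac15(s+\frac54t)^2$:
\begin{align*}
 \mathfrak d(f)&=\frac2{\mu I_0}\bigl(w,(A-\tfrac34B)y\rho\bigr)(w,By\rho)
 \le\frac2{5\mu I_0}\bigl(w,(A+\tfrac12B)y\rho\bigr)^2\\
 &\le\frac2{5\mu}\Var(A+\tfrac12B)\norm w_2^2\le\frac1{20\mu}\norm f_2^2 .
\end{align*}
Since $\mu>1$ and $f\ne0$, this is a contradiction.

\paragraph{The first angular mode.}
Take $e=G=\partial_1\rho$, and put $g_1=\nabla e$ and $g_2=\partial_1(y\rho)$. By
\eqref{eq:orth}, $(w,ye)=(w,g_2)$. Integration by parts gives
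$(g_1,g_2)=-2\norm e_2^2$. So \eqref{eq:Dd} and \eqref{eq:rank2} give
\begin{equation}\label{eq:mode1}
 \mathcal D(f)=\frac{(w,g_1)(w,g_2)}{\norm e_2^2}
 \le\Bigl(\frac{\norm{g_1}_2\norm{g_2}_2}{2\norm e_2^2}-1\Bigr)\norm w_2^2 .
\end{equation}
Put $\mu_2=\Ex A^2\ge\mu^2$. We have
\[
 \norm e_2^2=2\int\rho|\nabla Q|^2=2I_0\mu_2,\qquad
 \norm{g_2}_2^2=\tfrac12\norm{D_2\rho}_2^2=2I_0\Ex[AB].
\]
Let $q=\norm{g_2}_2^2/\norm e_2^2=\Ex[AB]/\mu_2$. By Lemma~\ref{lem:moments} and the
Cauchy--Schwarz inequality $\Ex[AB]^2\le\Ex[A^2B]\,\Ex B$,
\[
 q\le\frac\mu{\mu_2},\qquad
 q\le\frac{\sqrt{\mu_2-\mu/3}}{\mu_2}\le\frac{\sqrt{\mu^2-\mu/3}}{\mu^2}<0.775 .
\]
In the last two steps we used monotonicity in $\mu_2\ge\mu^2$ and in
$\mu\ge\frac{15}{14}$. Next,
$\int|\nabla Q|^4=I_0\Ex[A^3B]\le I_0A_0(\mu_2-\mu/3)$. So (f) gives
\[
 \frac{\norm{g_1}_2^2}{\norm e_2^2}
 \le A_0\Bigl(1-\frac\mu{3\mu_2}\Bigr)-1+\frac{39}5-\frac{6\mu}{5\mu_2}
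 \le8.734-1.844\,q .
\]
The function $q(8.734-1.844q)$ increases on $[0,0.775]$. Therefore
\[
 \frac{\norm{g_1}_2^2\norm{g_2}_2^2}{\norm e_2^4}<5.662<2.38^2 .
\]
By \eqref{eq:mode1}, $\mathcal D(f)\le0.19\norm f_2^2$. This contradicts (b) and completes
the proof.\qed

\end{document}
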